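\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\cO{\mathcal{O}}
\newcommand{\cHom}{\mathcal{H}\!{\it om}}
\newcommand{\Hpar}{H^1_{\mathrm{par}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Defi}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}

\begin{document}

\title{The Deligne--Simpson Problem for Fuchsian $q$-Difference Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for the existence of an irreducible Fuchsian $q$-difference system, $|q|\neq 1$, with prescribed local data. The rank, the Jordan types and the exponents are arbitrary. The condition is expressed through the roots and the periods of an anticanonical rational surface. We use shifts of the exponents, changes of uniformization of the curve $\C^*/q^{\Z}$, and deformations to roots of unity to reduce to statements about spectral curves.
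\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Deligne--Simpson problem asks which local monodromies occur for irreducible Fuchsian differential systems on $\P^1$. Crawley-Boevey solved its additive version in \cite{CB03}, and proposed an answer in terms of a root system in \cite{CB04}. His condition was shown to be sufficient by Crawley-Boevey and Shaw \cite{CBS}, and necessary by Crawley-Boevey and Hubery \cite{CBH} and by Shu \cite{Shu}.

The same question can be asked for $q$-difference systems
\begin{equation}\label{eq:system}
Y(qz)=A(z)Y(z),\qquad A\in \GL_n(\C(z)),
\end{equation}
whose global theory goes back to Birkhoff \cite{Bir}. We assume $0<|q|<1$, the case $|q|>1$ being equivalent, and we write the elliptic curve $E=\C^*/q^{\Z}$ multiplicatively. The \emph{local type} of a Fuchsian system consists of its Jordan forms at $0$ and $\infty$, with eigenvalues in $E$, and of its elementary divisors along each $q$-orbit in $\C^*$.

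As we recall in Sections \ref{sec:systems} and \ref{sec:surfaces}, the discrete part of a local type is a divisor class $D$ on a rational surface, lying in the orthogonal complement $\Lambda$ of an anticanonical cycle. The continuous part defines a \emph{period} homomorphism $\wp\colon\Lambda\to E$. The lattice $\Lambda$ contains a set of \emph{positive roots}, which depends neither on $q$ nor on $\wp$, see Definition \ref{def:roots}. We put $p(D)=1+D^2/2$. Our main result is the following.

\begin{Thm}[Main Theorem]\label{thm:main}
An irreducible Fuchsian $q$-difference system with a given local type exists if and only if both of the following conditions hold.
\begin{enumerate}
\item The class $D$ is a positive root, and $\wp(D)=1$.
\item If $D=D_1+\dots+D_s$, where $s\geq 2$ and the $D_j$ are positive roots with $\wp(D_j)=1$, then
\[
p(D)>p(D_1)+\dots+p(D_s).
\]
\end{enumerate}
In this case, the moduli space of such systems is smooth of dimension $2p(D)$.
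\end{Thm}

We make no genericity or semisimplicity assumption. Irregular systems and the case $|q|=1$ are not treated.

Rigid $q$-difference systems were studied by Roques \cite{Roq}, and Sakai and Yamaguchi \cite{SY} introduced spectral types and a $q$-analogue of middle convolution. The work closest to ours is that of Rains. In \cite{Rai13} he identified the commutative relaxation $q=1$ of the problem with a question about curves on an anticanonical surface, and studied it in those terms. In \cite{Rai16,Rai19} he interpreted difference equations as sheaves on noncommutative deformations of these surfaces. The lattice, the role of the shifts of the parameters, and the relation to orders when $q$ is a root of unity all come from this picture. To our knowledge, a complete criterion for irreducible systems was not known.

Let us describe the proof. We work with $q$-connections, which are models of \eqref{eq:system} on vector bundles over $\P^1$, and we use three tools.
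\begin{enumerate}
\item \emph{Equivalences.} Multiplying the exponents by powers of $q$ does not change the problem. By Birkhoff's correspondence, neither does replacing $q$ by another $q'$ with $\C^*/q'^{\Z}\cong E$.
\item \emph{Deformations.} A $q$-connection with only scalar endomorphisms deforms with $q$ and with its exponents, as long as the Fuchs relation is preserved.
\item \emph{The pairing on the tangent space} of the moduli space, which is non-degenerate and additive in filtrations.
\end{enumerate}

For existence, a spectral curve gives a system with general exponents. The equivalences in (1) move the prescribed exponents through a Zariski dense set, so they can be made general as well. If all the systems so obtained were reducible, (3) would produce a decomposition of $D$ that violates condition (2) of the Main Theorem.

For the converse, a numerical argument shows that a decomposition violating this condition forces the presence of an isotropic class $e$ with $D\cdot e\leq 1$. This is parallel to the description of totally semistable walls on K3 surfaces by Bayer and Macr\`i \cite{BM}, and to the exceptional cases in \cite{CB01}. We then deform to a root of unity, where $q$-connections become sheaves on a surface with a genus one fibration. There we find a subobject or a quotient of bounded degree, which contradicts irreducibility.

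\subsection*{Structure of the paper}
Sections \ref{sec:systems} and \ref{sec:surfaces} review $q$-connections and anticanonical surfaces. Section \ref{sec:deformations} contains the deformation theory, and Section \ref{sec:roots} the reduction to roots of unity. We prove sufficiency in Section \ref{sec:existence} and necessity in Section \ref{sec:necessity}.

\section{Review: $q$-difference systems}\label{sec:systems}

\subsection{Local types}
Our reference is \cite{Sau}. Systems are considered up to the gauge transformations $A\mapsto F(qz)A(z)F(z)^{-1}$, with $F\in\GL_n(\C(z))$. A system is \emph{irreducible} if it is not equivalent to a block triangular one. It is \emph{Fuchsian} if, locally at $0$ and at $\infty$, it is equivalent to a system with constant matrix. The two constant matrices give exponents in $E$, and a Jordan partition for each exponent.

For $t\in\C^*$, let $\lambda_t\in\Z^n$ be the non-increasing sequence of the orders of the elementary divisors, at $z=t$, of
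\[
A(q^Nz)A(q^{N-1}z)\cdots A(q^{-N}z),\qquad N\gg0.
\]
It is gauge invariant, and depends only on the image of $t$ in $E$. Almost all the $\lambda_t$, $t\in E$, vanish, and the sum of all their entries is zero. A \emph{local type} is any collection of exponents, partitions and sequences $\lambda_t$ of this shape.

Birkhoff's correspondence, in the form proved in \cite{Sau}, is an equivalence between Fuchsian systems and triples $(F_0,\Psi,F_\infty)$. Here $F_0$ and $F_\infty$ are semistable bundles of degree zero on $E$, and $\Psi$ is a meromorphic isomorphism between them. The data at $0$ and $\infty$ are the isomorphism classes of $F_0$ and $F_\infty$, and the $\lambda_t$ record the elementary divisors of $\Psi$. This has the following consequence.

\begin{Prop}\label{prop:Birkhoff}
The set of local types of irreducible Fuchsian systems depends only on $E$, and not on its presentation as $\C^*/q^\Z$.
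\end{Prop}

Fix a local type. Choose an effective divisor $H$ of degree $m\geq1$ on $\C^*$ such that all the sequences
\[
\nu_t=\lambda_t+(h_t,\dots,h_t)
\]
are non-negative, where $h_t$ is the number of points of $H$ over $t\in E$. Let $c$ be the product of the points of $H$. We now have three collections of partitions labelled by points of $E$: those at $0$, those at $\infty$, and the $\nu_t$.

Let $I_0$, $I_\infty$ and $I_1$ index the columns of their Young diagrams, and let $I$ be the disjoint union. The column $i$ has a height $\mu_i$ and a label $\bar\xi_i\in E$. We order each $I_x$ so that the columns of each diagram have non-increasing heights.

\begin{Defi}
The lattice $\Lambda$ consists of the integer vectors $D=(n;(\mu_i)_{i\in I})$ with
\[
\sum_{i\in I_0}\mu_i=\sum_{i\in I_\infty}\mu_i=n,\qquad \sum_{i\in I_1}\mu_i=mn.
\]
It carries the even form $D\cdot D'=mnn'-\sum\mu_i\mu_i'$. We call $n=\rk D$ the \emph{rank} of $D$. For $\xi$ in the torus $\T=(\C^*)^I$ we put
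\[
\wp_\xi(D)=c^n\prod_{i\in I_0}\xi_i^{\mu_i}\prod_{i\in I_\infty\cup I_1}\xi_i^{-\mu_i}\in\C^*.
\]
The same formula, applied to $\bar\xi$, defines $\wp\colon\Lambda\to E$.
\end{Defi}

The map $D\mapsto(\mu_i)$ identifies $\Lambda$ with a saturated sublattice of $\Z^I$. The classes of rank zero form a negative definite lattice.

We keep $I$ and $\bar\xi$ fixed. Every $D\in\Lambda$ with $n>0$ and all $\mu_i\geq0$ defines a local type $(D,\bar\xi)$: in each $I_x$, the partition at $t$ has columns $\{\mu_i:\bar\xi_i=t\}$. We say that $D$ is \emph{sorted} if $\mu_i\geq\mu_j$ whenever $i<j$ lie in the same $I_x$ and $\bar\xi_i=\bar\xi_j$. The class of the original local type is sorted.

\subsection{$q$-connections}
In this subsection we allow any $q\in\C^*$, except in Lemma \ref{lem:dictionary}. Let $\sigma(z)=qz$. The following is the multiplicative analogue of the $d$-connections of \cite{AB}.

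\begin{Defi}
A \emph{$q$-connection} is a vector bundle $V$ on $\P^1$ with a map
$\varphi\colon V\to\sigma^*V(H)$ that is invertible at $0$ and $\infty$. Its \emph{local operators} are
\[
a_0=\varphi|_0,\qquad a_\infty=\varphi|_\infty,\qquad a_1=\text{multiplication by $z$ on }T_V:=\coker\varphi.
\]
It has \emph{type} $(D,\xi)$ if, for all $x$ and $t\in\C^*$, the Jordan partition of $a_x$ at $t$ has columns $\{\mu_i: i\in I_x,\ \xi_i=t\}$. It is a \emph{brick} if its only endomorphisms are scalars.
\end{Defi}

The generic fibre of $V$ is a Fuchsian system. Subsystems correspond to invariant subbundles, and an irreducible $q$-connection is a brick. Comparing the values of $\det\varphi$ at $0$ and $\infty$ gives the Fuchs relation
\begin{equation}\label{eq:Fuchs}
\wp_\xi(D)=\frac{c^n\det a_0}{\det a_\infty\det a_1}=q^{\deg V}.
\end{equation}

We call $\xi$ \emph{simple} if its coordinates are distinct within each $I_x$. In that case the local operators are semisimple. A lift $\xi$ of $\bar\xi$ is \emph{non-resonant} if, within each $I_x$, the equality $\bar\xi_i=\bar\xi_j$ implies $\xi_i=\xi_j$.

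We will use a standard fact on conjugacy classes \cite{Kra}. Fix a flag with graded pieces of dimensions $\mu_i$, and consider the matrices that preserve it and act on these pieces by scalars $\xi_i$. They all lie in the closure of the class described above by $(\mu,\xi)$. Those lying in the class itself form a dense open subset, defined by the condition that the centralizer has the minimal dimension $\sum\mu_i^2$.

\begin{Lem}\label{lem:dictionary}
Let $0<|q|<1$, and let $\xi$ be a lift of $\bar\xi$.
\begin{enumerate}
\item If $\xi$ is non-resonant, the systems of local type $(D,\bar\xi)$ are exactly the generic fibres of the $q$-connections of type $(D,\xi)$.
\item If $\xi$ is simple and $V$ has type $(D,\xi)$, each partition in the local type of its generic fibre is dominated by the corresponding partition of $(D,\bar\xi)$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) A non-resonant $q$-connection is locally equivalent at $0$ to the constant system $a_0$, and similarly at $\infty$. On each $q$-orbit, $\varphi$ fails to be invertible at one point at most. Hence $\nu_t$ is the type of $T_V$ at that point.

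Conversely, take a system of local type $(D,\bar\xi)$. Choose lattices at $0$ and $\infty$ with eigenvalues $\xi_i$, and extend them to a bundle $V$. On each orbit, $\varphi\colon V\dashrightarrow\sigma^*V(H)$ is invertible outside a finite set. Let $t$ be the chosen representative of the orbit, or any point of it if none was chosen. Use $\varphi$ to transport the lattices from $\infty$ to the points $t,q^{-1}t,\dots$, and from $0$ to the points $qt,q^2t,\dots$. This modifies $V$ at finitely many points. Afterwards $\varphi$ is invertible along the orbit except at $t$, where it has type $\nu_t\geq0$.

(2) In the local normal form at $0$, the only non-constant terms map the eigenspace of $\xi_i$ to the eigenspaces of $q^k\xi_i$ with $k>0$. After shearing to a constant matrix, the nilpotent part therefore lowers a flag with graded dimensions $\mu_i$. The same holds at $\infty$. Along an orbit, the cokernel of the composition of the maps $\varphi$ has a filtration whose graded pieces are semisimple of lengths $\mu_i$. We conclude by the fact recalled above.
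\end{proof}

\section{Review: Anticanonical surfaces}\label{sec:surfaces}

This section follows \cite{Rai13}; for periods see also \cite{GHK}. Compactify the total space of $\cO(H)$, with fibre coordinate $y$, to a ruled surface. The curves $z=0,\infty$ and $y=0,\infty$ form an anticanonical cycle. For $\xi\in\T$, let $X_\xi$ be the blow-up at the points
\[
(0,\xi_i),\ i\in I_0,\qquad (\infty,\xi_i),\ i\in I_\infty,\qquad (\xi_i,0),\ i\in I_1.
\]
The points are blown up in order, always on the strict transform of the cycle. The final strict transform $B$ is anticanonical.

The $X_\xi$ form a smooth projective family over $\T$. A different divisor $H$ of degree $m$ gives the same family, up to a translation of $\T$. Let $s$ be the pullback of the zero section, and let $E_i$ be the total exceptional classes. The map
\[
D\mapsto ns-\sum\mu_iE_i
\]
identifies $\Lambda$ with the orthogonal complement of the components of $B$. The bundle $\cO_B(D)$ is trivial if and only if $\wp_\xi(D)=1$. In particular, the class of a curve disjoint from $B$ lies in $\ker\wp_\xi$. By adjunction, an integral curve of negative square is a component of $B$, a $(-1)$-curve, or a $(-2)$-curve disjoint from $B$.

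\begin{Defi}\label{def:roots}
A class $D\in\Lambda$ is a \emph{positive root} in each of the following cases:
\begin{enumerate}
\item $D=E_i-E_j$, with $i<j$ in the same $I_x$;
\item $D$ is the class of a $(-2)$-curve on $X_\xi$, disjoint from $B$, for some simple $\xi$;
\item $D\neq0$, and $D$ is nef on $X_\xi$ for very general $\xi$.
\end{enumerate}
The roots in (1) and (2) are \emph{real}, and those in (3) are \emph{imaginary}. We write $R^+_\wp$ for the set of positive roots in $\ker\wp$, and $\Sigma\subset R^+_\wp$ for the set of those satisfying condition (2) of the Main Theorem.
\end{Defi}

The roots in (2) and (3) have positive rank and non-negative $\mu_i$. It follows that a class has only finitely many decompositions into positive roots. So every $D\in R^+_\wp$ is a sum of elements $D_j\in\Sigma$ with $\sum p(D_j)\geq p(D)$.

Since $(-1)$-curves deform, an imaginary root is nef on $X_\xi$ as soon as it is non-negative on the $(-2)$-curves disjoint from $B$. For nef classes we use the following theorem of Harbourne.

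\begin{Thm}[{\cite[Theorem III.1]{Har}}]\label{thm:Harbourne}
Let $D\neq0$ be nef on $X_\xi$, with $\cO_B(D)$ trivial.
\begin{enumerate}
\item If $D^2=0$, then $D=rC$, where $|C|$ is a base point free pencil with integral general member.
\item If $D^2>0$, then either $|D|$ is base point free, or its fixed part is a $(-2)$-curve disjoint from $B$.
\end{enumerate}
\end{Thm}

A $1$-connection is a twisted Higgs bundle. It is the same as a pure one-dimensional \emph{spectral sheaf} on the total space of $\cO(H)$. The restrictions of this sheaf to $z=0$, $z=\infty$ and $y=0$ are the modules defined by the three local operators.

\begin{Lem}\label{lem:spectral}
Let $V$ be a $1$-connection of type $(D,\xi)$. Assume that $\mu_i\geq\mu_j$ whenever $i<j$ lie in the same $I_x$ and $\xi_i=\xi_j$. Then the spectral sheaf of $V$ is the direct image of a pure sheaf $G$ on $X_\xi$, with $c_1(G)=D$ and with support disjoint from $B$.
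\end{Lem}

\begin{proof}
We blow up one point at a time. Near the point, take a minimal presentation of the sheaf by a square matrix. Its size $k$ is the number of Jordan blocks there, and its entries vanish at the point. Pull the matrix back and divide it by the equation of the exceptional curve. The cokernel is pure, and its direct image is the original sheaf. Its first Chern class is the pullback of the old one minus $k$ times the exceptional class. On the strict transform of the cycle, every Jordan block has become shorter by one. So each step removes the first column of a Young diagram, and at the end no column is left.
\end{proof}

\begin{Lem}\label{lem:matrix}
Let $\xi$ be simple, and let $C\subset X_\xi$ be an integral curve of class $D$, disjoint from $B$. Then, for every $q\in\C^*$, there is a $q$-connection of type $(D,\xi)$ and degree zero that is a brick.
\end{Lem}

\begin{proof}
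Choose a line bundle $L$ on $C$ with $H^0(L)=H^1(L)=0$. Its direct image on $\P^1$ is $\cO(-1)^n$, so multiplication by $y$ gives a matrix $A(z)\colon\cO^n\to\cO^n(H)$.

The fibre $z=0$ cuts on $C$ the divisor $\sum_{i\in I_0}E_i|_C$, and $y=\xi_i$ on $E_i$. Hence $A(0)$ is semisimple, with multiplicities $C\cdot E_i=\mu_i$. The same argument applies to the other two local operators.

Now regard $A$ as a $q$-connection on the trivial bundle. Its endomorphisms are the constant matrices commuting with $A(z)$. These are the endomorphisms of a torsion-free sheaf of rank one on an integral projective curve, so they are scalars.
\end{proof}

\section{Deformations of $q$-connections}\label{sec:deformations}

Here $q\in\C^*$ is arbitrary. For two $q$-connections $V$ and $W$, consider
\[
\cHom(V,W)\longrightarrow\cHom(V,\sigma^*W(H)),\qquad f\mapsto\sigma^*f\circ\varphi_V-\varphi_W\circ f.
\]
We take \v Cech cochains for the standard cover of $\P^1$, which is $\sigma$-invariant, and denote the total complex by $C(V,W)$. Its cohomology in degree zero is $\Hom(V,W)$. For $V=W$, its cohomology in degrees one and two gives the first order deformations and the obstructions.

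Write $\omega=\cO(-0-\infty)$, identified with the canonical bundle by the invariant form $dz/z$. Define $C_c(V,W)$ in the same way from
\[
\cHom(\sigma^*V(H),W)\otimes\omega\longrightarrow\cHom(V,W)\otimes\omega,\qquad g\mapsto g\varphi_V-(\sigma^{-1})^*(\varphi_Wg).
\]
By Serre duality, $H^i(C_c(V,W))$ is dual to $H^{2-i}(C(W,V))$.

There is an injective map $\iota\colon C_c(V,W)\to C(V,W)$, given on the two terms by
\[
g\mapsto(\sigma^{-1})^*(\varphi_Wg),\qquad h\mapsto\varphi_Wh.
\]
Its cokernel $C_{\mathrm{loc}}$ has three summands. Those at $0$ and $\infty$ compute $\Hom$ and $\Ext^1$ between the local operators at these points. The third is $\Hom(\sigma^*V(H),T_W)\to\Hom(V,T_W)$, which computes $\Ext^*(T_V,T_W)$. We put
\[
\Hpar(V,W)=\operatorname{im}\big(H^1(C_c)\to H^1(C)\big)=\ker\big(H^1(C)\to H^1(C_{\mathrm{loc}})\big).
\]

\begin{Lem}\label{lem:Euler}
\begin{enumerate}
\item Serre duality induces a non-degenerate pairing $\Omega$ on $\Hpar(V,V)$.
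\item Let $V$ and $W$ have types $(D,\xi)$ and $(D',\xi)$. Assume that $\xi$ is simple, or that it is a non-resonant lift and $D,D'$ are sorted. Then
\[
\dim\Hpar(V,W)=D\cdot D'+\dim\Hom(V,W)+\dim\Hom(W,V).
\]
\end{enumerate}
\end{Lem}

\begin{proof}
Up to sign, the transpose of $\iota$ is $g\mapsto g\varphi_V$, $h\mapsto\sigma^*h\circ\varphi_V$. The inclusion $\cHom(V,W)\otimes\omega\to\cHom(V,W)$ is a homotopy between this map and $\iota$. So the image of $H^1(\iota)$ is self-dual, which proves (1).

For (2), we have $\chi(C)=-mnn'$. Both cohomology groups of $C_{\mathrm{loc}}$ have dimension $\sum\mu_i\mu_i'$. The formula now follows from the exact sequence
\[
0\to\Hpar\to H^1(C)\to H^1(C_{\mathrm{loc}})\to\Hom(W,V)^*\to H^2(C)\to0.\qedhere
\]
\end{proof}

\begin{Prop}\label{prop:smooth}
Fix $D$ and $d\in\Z$. The stack of triples $(q,\xi,V)$, where $V$ is a brick of degree $d$ and type $(D,\xi)$, is smooth over
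\[
S_{D,d}=\{(q,\xi)\in\C^*\times\T:\ \wp_\xi(D)=q^d\}.
\]
Its relative tangent space at $V$ is $\Hpar(V,V)$.
\end{Prop}

\begin{proof}
An element of $H^0(C_c(V,V))$ is an endomorphism that vanishes at $0$. For a brick it is zero, so $H^2(C(V,V))=0$. Hence the stack of pairs $(q,V)$, with no condition on the local operators, is smooth over the $q$-line.

Add bases of $V_0$, $V_\infty$ and $T_V$. The local operators give a map to the hypersurface of quadruples $(q,a_0,a_\infty,a_1)$ that satisfy the second equality in \eqref{eq:Fuchs}. This hypersurface is smooth over the $q$-line. By the exact sequence above, for fixed $q$ the differential of $(a_0,a_\infty,a_1)$ has corank one. So the map to the hypersurface is smooth.

Finally, the construction with flags recalled before Lemma \ref{lem:dictionary} puts the prescribed conjugacy classes in a smooth family over $\T$. The statement follows by base change to this family.
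\end{proof}

The next result bounds the size of a moduli space in which every object is reducible.

\begin{Prop}\label{prop:additive}
Let $\xi$ be simple. Assume that there are bricks of type $(D,\xi)$, and that all of them are reducible. Then there are irreducible $q$-connections $N_1,\dots,N_s$ of types $(D_j,\xi)$, with $s\geq2$, such that
\[
D=\sum D_j\qquad\text{and}\qquad p(D)\leq\sum p(D_j).
\]
\end{Prop}

\begin{proof}
Let $U$ be an irreducible smooth chart of the stack of bricks of type $(D,\xi)$. The flags of invariant subbundles are parameterized by countably many varieties over $U$. Among those that dominate $U$, choose one, $U'$, whose flags have maximal length $s$. By assumption $s\geq2$.

Take a very general point of $U'$, and let $V$ be the corresponding filtered $q$-connection. The differential of $U'\to U$ is surjective at this point. The graded pieces $N_j$ are irreducible, since otherwise the flag could be refined over a variety dominating $U'$. Their local operators are semisimple, and their classes add up to $D$.

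Let $C^F$, $C^F_c$ and $C^F_{\mathrm{loc}}$ be the complexes defined using only maps that preserve the filtration. By the choice of the point, the inclusion of $\Hpar(V,V)$ in $H^1(C)$ lifts to a linear map to $H^1(C^F)$.

Since the local operators are semisimple, the filtrations of $V_0$, $V_\infty$ and $T_V$ split compatibly with them. Near the support of $T_V$, the filtered resolution $V\to\sigma^*V(H)$ of $T_V$ then splits too. Therefore $C^F_{\mathrm{loc}}$ is a direct summand of $C_{\mathrm{loc}}$. It follows that the chosen lift of any $u\in\Hpar(V,V)$ comes from $H^1(C^F_c)$. In particular, its graded pieces $u_j$ lie in $\Hpar(N_j,N_j)$.

The trace of a product of filtered maps is the sum of the traces on the graded pieces. Hence
\[
\Omega(u,u')=\sum_j\Omega(u_j,u_j').
\]
As $\Omega$ is non-degenerate, the map $u\mapsto(u_j)$ is injective. By Lemma \ref{lem:Euler}, its source has dimension $2p(D)$ and its target has dimension $\sum 2p(D_j)$.
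\end{proof}

\section{Reduction to roots of unity}\label{sec:roots}

Let $q$ be a primitive $\ell$-th root of unity. Let $\rho\colon\P^1\to\P^1$ be the map $w=z^\ell$, and put $H^\flat=\rho_*H$. The composition of the $\ell$ translates of $\varphi$ is an $\cO$-linear map
\[
\Phi\colon V\to V(\rho^*H^\flat).
\]
It makes $\rho_*V$ a sheaf on the total space of $\cO(H^\flat)$. The following statement is a multiplicative version of the correspondence between connections and Higgs bundles in positive characteristic \cite{BB}. Compare also the description by orders in \cite{Rai19}.

\begin{Prop}\label{prop:Cartier}
Let $V$ have type $(D,\xi)$. Assume that, within each $I_x$, the equality $\xi_i^\ell=\xi_j^\ell$ implies $\xi_i=\xi_j$. Let $\Gamma$ be the curve $\det(y-\Phi\,|\,\rho_*V)=0$. There is an equivalence $N\mapsto N^\flat$ between
\begin{itemize}
\item the $q$-connections $N$ whose local eigenvalues are among those of $V$, and such that $\rho_*N$ is an $\cO_\Gamma$-module;
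\item the $1$-connections for the divisor $H^\flat$ whose spectral sheaf is an $\cO_\Gamma$-module.
\end{itemize}
It preserves ranks and Jordan partitions, and raises the local eigenvalues to the $\ell$-th power. For an inclusion of finite colength, it divides the colength by $\ell$.
\end{Prop}

\begin{proof}
Trivialize $\cO(H)$ over $\C$, compatibly with its trivialization at $0$. The operator $\tau=(\sigma^{-1})^*\circ\varphi$ acts on $\rho_*N$ and satisfies
\[
z^\ell=w,\qquad\tau^\ell=y,\qquad z\tau=q\tau z.
\]
On the torus where $w$ and $y$ are invertible, these relations define an Azumaya algebra of degree $\ell$. Let $\Gamma^\circ$ be the intersection of $\Gamma$ with the torus. The Brauer group of a complex curve is trivial, so the algebra splits on $\Gamma^\circ$. This gives the equivalence over $\Gamma^\circ$. We now describe it over the completions at the remaining points.

Consider a point $(0,t^\ell)$, with $t$ an eigenvalue of $a_0$. Let $N^t$ be the summand of the completed stalk of $N$ at $0$ on which the $\C[[w]]$-linear operator $\tau-t$ is topologically nilpotent. By the assumption on $\xi$, the completed stalk is
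\[
\bigoplus_t N^t\otimes_{\C[[w]]}\C[[z]].
\]
On $N^t$, the operator $\tau$ is the branch of $y^{1/\ell}$ with value $t$. So $N\mapsto N^t$ is an equivalence with the modules over the completed local ring of $\Gamma$ that are finite and free over $\C[[w]]$. The action of $y$ on $N^t/wN^t$ is that of $a_0^\ell$. The points over $w=\infty$ are treated in the same way.

Consider a point $(t^\ell,0)$, with $t$ an eigenvalue of $a_1$. The map $\varphi$ is invertible at all the points of $\rho^{-1}(t^\ell)$ other than $t$. Hence the completed stalks at these $\ell$ points are determined by the one at $t$, together with its operator $\Phi$. The cokernel of this operator is the stalk of $T_N$ at $t$. We take the summand on which $\Phi$ is topologically nilpotent.

Over each punctured formal neighbourhood, the local functor and the one on $\Gamma^\circ$ are Morita equivalences for the same algebra. They differ by an invertible module over an Artinian ring, so they are isomorphic. We choose such isomorphisms and glue. The assertions on ranks, partitions and colengths can be read off from the local descriptions.
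\end{proof}

Below, $X_{\xi^\ell}$ denotes the surface constructed from $H^\flat$ and the points $\xi_i^\ell$. Its period homomorphism is $\wp_\xi^\ell$.

\begin{Cor}\label{cor:root}
Let $q\in\C^*$, and let $V$ be a brick of type $(D,\xi)$. Then $D$ is a positive root.
\end{Cor}

\begin{proof}
By Proposition \ref{prop:smooth}, bricks of class $D$ exist over a non-empty open subset of $S_{D,d}$. Every component of $S_{D,d}$ dominates the $q$-line. So we may assume that $q$ has finite order $\ell$, and that $\xi$ is very general in a component of the fibre. Then $\ker\wp_\xi^\ell\subset\Q D$, and in particular $\xi^\ell$ is simple.

Proposition \ref{prop:Cartier} and Lemma \ref{lem:spectral} give an effective divisor of class $D$ on $X_{\xi^\ell}$, disjoint from $B$. The class of each of its components is a positive multiple of $D$. If $D^2\geq0$, this shows that $D$ is nef on $X_{\xi^\ell}$, and hence on the very general surface. Otherwise $D^2=-2$ by Lemma \ref{lem:Euler}. Then $D$ is primitive, and the divisor is a single $(-2)$-curve.
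\end{proof}

\section{Existence of irreducible systems}\label{sec:existence}

We return to $0<|q|<1$, and prove that the conditions of the Main Theorem are sufficient.

\begin{Thm}\label{thm:existence}
Let $D\in\Sigma$ have positive rank. Then $D$ is sorted, and there is an irreducible system of local type $(D,\bar\xi)$.
\end{Thm}

\begin{proof}
\textbf{Choice of $q$.} Write $D=kD_0$, with $D_0$ primitive. The point $\wp(D_0)$ is torsion, so it lies on a closed circle subgroup of $E$. Any such subgroup is the image of the unit circle under some uniformization of $E$. By Proposition \ref{prop:Birkhoff}, we may therefore assume that $\wp(D_0)$ is the image of a root of unity $\eta$. It has the same order as $\wp(D_0)$, so $\eta^k=1$. The set
\[
Z=\{\xi\in\T:\ \wp_\xi(D_0)=\eta\}
\]
is a translate of a subtorus. The lifts of $\bar\xi$ that lie in $Z$ are Zariski dense in $Z$, because $D_0$ is primitive and $q$ has infinite order.

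\textbf{Construction of a brick.} We claim that, for some simple $\xi\in Z$, the class $D$ contains an integral curve on $X_\xi$ disjoint from $B$. If $D$ is real, then $k=1$, and this holds by definition.

If $D$ is imaginary, take $\xi\in Z$ very general, so that $\ker\wp_\xi\subset\Z D_0$. There are no $(-2)$-curves disjoint from $B$, hence $D$ is nef. If $D^2>0$, the claim follows from Theorem \ref{thm:Harbourne} and Bertini's theorem. If $D^2=0$, then $\eta$ has order exactly $k$: otherwise $D$ would be a sum of several isotropic elements of $R^+_\wp$. So $r=1$ in Theorem \ref{thm:Harbourne}(1), and the claim follows again.

By Lemma \ref{lem:matrix} and Proposition \ref{prop:smooth}, bricks of type $(D,\xi)$ exist for all $\xi$ in a non-empty open subset of $Z$. By density, they exist for some simple lift $\xi$ of $\bar\xi$.

\textbf{Irreducibility.} Suppose that all these bricks are reducible, and let $D=\sum D_j$ be the decomposition given by Proposition \ref{prop:additive}. The $D_j$ are positive roots by Corollary \ref{cor:root}, and $\wp(D_j)=1$ by \eqref{eq:Fuchs}. This contradicts $D\in\Sigma$. So there is an irreducible $q$-connection of type $(D,\xi)$.

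\textbf{Adjusting the partitions.} Apply Lemma \ref{lem:dictionary} to its generic fibre. We obtain an irreducible non-resonant model $V$, whose local operators lie in the closures of the classes prescribed by $(D,\bar\xi)$. We saw in the proof of Proposition \ref{prop:smooth} that the map to the local operators is smooth. Therefore $V$ is a limit of $q$-connections whose local operators lie in the prescribed classes.

Along such a family the eigenvalues are constant. By \eqref{eq:Fuchs}, an invariant subbundle then has one of finitely many degrees. The corresponding Quot schemes are proper, so irreducibility is an open condition. This gives an irreducible system of local type $(D,\bar\xi)$.

Finally, let $D^+$ be the class obtained by sorting $D$. It defines the same local type, so it lies in $R^+_\wp$ by Corollary \ref{cor:root}. Moreover $p(D^+)=p(D)$, and $D-D^+$ is a sum of rank zero elements of $R^+_\wp$. Since $D\in\Sigma$, we get $D=D^+$.
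\end{proof}

\begin{Cor}\label{cor:positive}
Let $D$ be sorted, and assume that there is an irreducible system of local type $(D,\bar\xi)$. Then $D\cdot D'\geq0$ for every $D'\in\Sigma$ different from $D$. In particular, this holds when $D\in\Sigma$ has positive rank.
\end{Cor}

\begin{proof}
If $D'=E_i-E_j$, then $\bar\xi_i=\bar\xi_j$, and so $D\cdot D'=\mu_i-\mu_j\geq0$. If $D'$ has positive rank, Theorem \ref{thm:existence} gives an irreducible system of class $D'$. The two systems have different local types, so there are no non-zero morphisms between them. Apply Lemma \ref{lem:Euler}(2) to their models for a common non-resonant lift.
\end{proof}

\section{Necessity of the conditions}\label{sec:necessity}

In this section $D$ is sorted, $\xi$ is a non-resonant lift of $\bar\xi$, and $V$ is an irreducible $q$-connection of type $(D,\xi)$. By Corollary \ref{cor:root} and \eqref{eq:Fuchs}, we have $D\in R^+_\wp$. We want to show that $D\in\Sigma$. The first step is numerical.

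\begin{Lem}\label{lem:numerical}
If $D\notin\Sigma$, then $D^2\geq0$, and there is $e\in\Sigma$ such that
\[
e^2=0,\qquad \rk e<\rk D,\qquad D\cdot e\in\{0,1\}.
\]
\end{Lem}

\begin{proof}
Write $D$ as a sum of at least two elements of $\Sigma$, whose values of $p$ add up to at least $p(D)$. Let $D_1,\dots,D_r$ be the imaginary summands and $P$ their sum. Let $Q$ be the sum of the real summands.

By Corollary \ref{cor:positive}, the classes $D,D_1,\dots,D_r$ pair non-negatively with every summand. In particular $D^2\geq0$. Since $D^2=P^2+P\cdot Q+D\cdot Q$, the inequality for $p$ reads
\begin{equation}\label{eq:inequality}
2\sum_{i<j}D_i\cdot D_j+P\cdot Q+D\cdot Q\leq 2r-2.
\end{equation}
All the terms on the left are non-negative, so $r\geq1$. We will use the Hodge index theorem: two non-zero orthogonal classes of non-negative square are isotropic and proportional.

If $r=1$, then $Q\neq0$ and $P\cdot Q=Q^2=0$. So $Q$ is an isotropic class of positive rank, proportional to $D_1$. We take $e=D_1$.

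Suppose that $r\geq2$ and that all the $D_i$ are isotropic and proportional. Let $e$ be one of smallest rank. Then $r(e\cdot Q)\leq P\cdot Q\leq2r-2$, and hence $D\cdot e=e\cdot Q\leq1$.

In the remaining case, consider the graph on $\{1,\dots,r\}$ with an edge between $i\neq j$ whenever $D_i\cdot D_j>0$. It is complete multipartite and connected. By \eqref{eq:inequality}, it is a star, all its edges have $D_i\cdot D_j=1$, and $P\cdot Q=0$. If $r\geq3$, the leaves are mutually orthogonal, hence isotropic. If $r=2$, then $D_1^2D_2^2\leq1$, so one of the two classes is isotropic. An isotropic leaf $e$ satisfies $D\cdot e=1$.
\end{proof}

The geometric input that excludes such a class is the following.

\begin{Lem}\label{lem:genusone}
Let $F$ be an integral curve of arithmetic genus one on a smooth projective surface. Let $G$ be a pure one-dimensional sheaf whose support contains $F$, with $c_1(G)\cdot F\leq1$. For every $b\in\Z$, there is a torsion-free sheaf $L$ of rank one on $F$, with $\chi(L)=b$, such that
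\[
\Hom(L,G)\neq0\qquad\text{or}\qquad\Hom(G,L)\neq0.
\]
\end{Lem}

\begin{proof}
A non-zero torsion-free sheaf on $F$ with $\chi\geq0$ receives a non-zero map from a torsion-free sheaf of rank one with $\chi=0$. Indeed, either it has a section, or it is semistable with $\chi=0$. In the second case its Jordan--H\"older factors have rank one \cite{FMW}. After twisting, the same holds for slope $\chi/\rk\geq b$ and sheaves of rank one with $\chi=b$. Dually, a torsion-free sheaf of slope at most $b$ maps non-trivially to one of rank one with $\chi=b$.

Let $K$ and $K'$ be the kernel and the cokernel of $G\to G(F)$. They are $\cO_F$-modules of the same rank $r\geq1$, and $K$ is torsion-free. We have
\[
\chi(K')-\chi(K)=c_1(G)\cdot F\leq1.
\]
So $\chi(K)\geq rb$ or $\chi(K')\leq rb$. Apply the first paragraph to $K$, or to $K'$ modulo torsion.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
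Sufficiency is Theorem \ref{thm:existence}. The statement on the moduli space follows from Lemma \ref{lem:dictionary}, Lemma \ref{lem:Euler} and Proposition \ref{prop:smooth}. For necessity, assume that $D\notin\Sigma$, and let $e$ be as in Lemma \ref{lem:numerical}.

Put $\Lambda'=\Z e+\Z D$. Define a homomorphism $j\colon\Lambda'\to\Z$ by $\wp_\xi(x)=q^{j(x)}$, so that $j(D)=\deg V$. Let $S$ be the irreducible component through $(q,\xi)$ of
\[
\{(q',\xi')\in\C^*\times\T:\ \wp_{\xi'}(x)=q'^{\,j(x)}\text{ for all }x\in\Lambda'\}.
\]
We use Proposition \ref{prop:smooth} and the properness of Quot schemes. They show that, over every point of a dense open subset $S^\circ\subset S$, there is a $q'$-connection $V'$ of type $(D,\xi')$ and degree $j(D)$ with the following property:
\begin{itemize}
\item[($*$)] $V'$ has no invariant subbundle of rank $\rk e$ and degree at least $j(e)$, and no quotient $q'$-connection of rank $\rk e$ and degree at most $j(e)$.
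\end{itemize}
Indeed, $V$ itself has this property, because it is irreducible and $0<\rk e<\rk D$.

\textbf{Choice of a root of unity.} We claim that $S^\circ$ contains a point where $q'$ has prime order $\ell$ and
\begin{equation}\label{eq:kernel}
\ker\wp_{\xi'}^\ell=\Lambda'.
\end{equation}
If $D\cdot e=1$, then $\Lambda'$ is unimodular, hence saturated. It is enough to take $\ell$ large and $\xi'$ very general in the fibre of $S$.

If $D\cdot e=0$, then $D$ is proportional to $e$. Write $e=k\delta$, with $\delta$ primitive. Since $e\in\Sigma$, the point $\wp(\delta)$ has order exactly $k$, and therefore $\Lambda'=\Z e$. Put $g=\gcd(k,j(e))$. The image of $S$ under $(q',\xi')\mapsto(q',t)$, with $t=\wp_{\xi'}(\delta)$, is an irreducible curve
\[
t^{k/g}=\eta\, q'^{\,j(e)/g},
\]
where $\eta$ is a primitive $g$-th root of unity. Choose a primitive $k$-th root of unity $t_1$ with $t_1^{k/g}=\eta$. If $q'$ has prime order $\ell\nmid k$, the curve contains a point $(q',t_1t_2)$ with $t_2^\ell=1$. At this point, $t^\ell$ has order $k$. For $\ell$ large, a very general $\xi'$ above it has the required property.

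Fix such a point, and put $X=X_{\xi'^\ell}$. Suppose that $\xi_i'^\ell=\xi_h'^\ell$, with $i$ and $h$ in the same $I_x$. Then $E_i-E_h\in\Lambda'$ by \eqref{eq:kernel}, so $\bar\xi_i=\bar\xi_h$. As $\xi$ is non-resonant, we get $j(E_i-E_h)=0$, and hence $\xi_i'=\xi_h'$. Since $D$ is sorted, Proposition \ref{prop:Cartier} and Lemma \ref{lem:spectral} both apply. They attach to $V'$ a pure sheaf $G$ on $X$ of class $D$. By \eqref{eq:kernel}, all the components of its support have classes in $\Lambda'$.

\textbf{The support contains a fibre.} First we check that $e$ is nef on $X$. Let $\beta$ be the class of a $(-2)$-curve disjoint from $B$. It lies in $\Lambda'$, which contains at most one class of square $-2$ up to sign. Thus either $\beta=E_i-E_h$ with $i<h$, or $\xi'^\ell$ is simple. In both cases $\beta\in R^+_\wp$. So $\beta$ is a sum of elements of $\Sigma$, and $e\cdot\beta\geq0$ by Corollary \ref{cor:positive}.

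The class $e$ is primitive in $\Lambda'$. By Theorem \ref{thm:Harbourne}, the system $|e|$ is a genus one pencil. The orthogonal complement of $e$ in $\Lambda'$ is $\Z e$, so every vertical integral curve disjoint from $B$ is a whole fibre.

If $D\cdot e=0$, all the components of the support of $G$ are vertical. If $D\cdot e=1$, the horizontal part is a section, of square $-2$. Since $D^2\geq0$, there is also a vertical component. In both cases the support of $G$ contains an integral fibre $F$ of class $e$.

\textbf{Conclusion.} Let $L$ be a torsion-free sheaf of rank one on $F$. By Proposition \ref{prop:Cartier}, its direct image on the ruled surface corresponds to a $q'$-connection $N_L$. This has rank $\rk e$, and it is irreducible because $F$ is integral. Its local eigenvalues have the multiplicities prescribed by $e$, so \eqref{eq:Fuchs} gives
\[
\deg N_L\equiv j(e)\pmod\ell.
\]
Any two such sheaves contain a common subsheaf of finite colength. Hence $\deg N_L-\ell\chi(L)$ does not depend on $L$. It follows that there is an integer $b$ such that $\deg N_L=j(e)$ whenever $\chi(L)=b$.

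Lemma \ref{lem:genusone} gives such an $L$ with a non-zero morphism to or from $G$. The morphism is non-zero at the generic point of $F$, which is not contracted in the ruled surface. We obtain a non-zero morphism $N_L\to V'$ or $V'\to N_L$.

In the first case, the saturation of the image has rank $\rk e$ and degree at least $j(e)$. In the second case, the image is a quotient of rank $\rk e$ and degree at most $j(e)$. Both contradict ($*$). Therefore $D\in\Sigma$.
\end{proof}

\begin{Ex}
Take $m=2$, and let $\delta=(2;1,1;1,1;1,1,1,1)$. This is the class of the linear problem for the $q$-Painlev\'e VI equation \cite{JS}, and it is the class of $B$. The imaginary roots are the positive multiples of $\delta$. Assume that no real root has trivial period. By the Main Theorem, an irreducible system of local type $(k\delta,\bar\xi)$ exists if and only if $\wp(\delta)$ has order exactly $k$ in $E$. These systems have rank $2k$, and their moduli space is two-dimensional. This includes the case $\wp(\delta)=q^{1/k}$, which for $k>1$ admits no non-resonant model of degree zero.
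\end{Ex}

\end{document}
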